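# The KPZ equation for noisy chains of limit-cycle oscillators and for two-dimensional bistable fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a ring of $N\asymp\varepsilon^{-2}$ locally coupled limit-cycle oscillators with noise of strength $\varepsilon$. If the coupling is reflection symmetric and the synchronous oscillation is diffusively stable, we prove that the phase field converges on the time scale $\varepsilon^{-4}$ to the Kardar–Parisi–Zhang equation, with explicit coefficients. The oscillators may be infinite dimensional. As a consequence, the invasion front of the two-dimensional stochastic lattice Nagumo equation converges to the KPZ equation, with a nonzero nonlinearity. The proof extends the isochron method of Giacomin, Poquet and Shapira from one oscillator to a medium.

## 1. Introduction

### 1.1 The problem and previous results

It has long been predicted that the phase of a noisy one-dimensional oscillatory medium obeys the KPZ equation [Ku, KPZ, GMSB]. The prediction is supported by simulations of oscillator lattices [GC] and by experiments on polariton condensates [Fo]. The same equation is expected for the interface along which a stable phase invades a metastable one in the plane. The usual derivations eliminate the amplitude or bulk variables formally, and such eliminations can give wrong answers [STW]. To my knowledge, neither prediction has been proved. The closest rigorous results are the following.

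* **One phase variable.** For one oscillator, Giacomin, Poquet and Shapira [GPS] proved that the dephasing converges to a Brownian motion with drift. Diffusion limits for the position of a one-dimensional front were proved by Funaki [Fu] and, for all fully pushed fronts, by Etheridge, Forien, Hughes and Penington [EFHP].
* **Extended patterns.** Without noise, modulations of wave trains and planar fronts are treated in [DSSS, RW]. With noise, van den Bosch and Hupkes [BH] proved long-time stability of planar fronts, without a nonlinear scaling limit.
* **Derivations of KPZ.** Known derivations use an exact microscopic Cole–Hopf transform [BG], explicit invariant measures [DT, DGP, Ya], or a closed equation for a scalar height with additive noise [HQ, HX, AC]. The nearest to our setting are the weak-noise theorems of Hairer and Quastel [HQ] and of Adhikari and Chatterjee [AC]; see also [LLWZ].

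Our systems have none of these three structures. The phase is coupled to amplitude variables, the noise is multiplicative, and the coefficients depend on the rapidly rotating phase itself.

### 1.2 The main theorem

Let $H$ be a real separable Hilbert space, $E=\mathbb R\oplus H$ and $\mathbf e=(1,0)$. A configuration is a sequence $\xi_j=(\theta_j,a_j)\in E$, and $(\tau_j\xi)_l=\xi_{j+l}$. Configurations on $\mathbb Z/N\mathbb Z$ are identified with periodic sequences, and elements of $E$ with constant sequences. A superscript $\theta$ denotes the first component. Consider the Itô system

$$d\xi_j=(F+\varepsilon^2F_*)(\tau_j\xi)\,dt+\varepsilon G(\tau_j\xi)\,dB_j,\qquad j\in\mathbb Z/N\mathbb Z. \tag{1}$$

The $B_j$ are independent cylindrical Wiener processes, and $G$ takes Hilbert–Schmidt values.

**(H1)** $F,F_*,G$ depend only on $\xi_{-r},\dots,\xi_r$. On a tube $\{|a_l|<r_0,\ |\theta_l-\theta_0|<r_0 \text{ for } |l|\le r\}$ they are smooth and bounded with all derivatives. They are invariant under $\xi\mapsto\xi+T\mathbf e$ and under the reflection $\xi_l\mapsto\xi_{-l}$. Finally, $F(t\mathbf e)=\mathbf e$ for all $t$.

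Thus $\xi_j=t\mathbf e$ is a synchronous oscillation of period $T$. Its linearization at wave number $k$ is

$$A(t,k)=\sum_l e^{\mathrm ikl}\,\partial_lF(t\mathbf e),$$

which is real and even in $k$, with $A(t,0)\mathbf e=0$. Let $\Phi(t,s,k)$ be its propagator.

**(H2)** For $k\notin2\pi\mathbb Z$, $\Phi(T,0,k)$ has spectral radius less than $1$. For $k=0$, the number $1$ is an isolated, algebraically simple eigenvalue, and the rest of the spectrum lies in the open unit disc. Its continuation $e^{T\Lambda(k)}$ satisfies $\Lambda(k)=-\nu k^2+O(k^4)$ with $\nu>0$.

Let $\psi(t)\in E^*$ be the periodic solution of $\dot\psi=-\psi A(t,0)$ with $\psi\mathbf e=1$. Put $G_0(t)=G(t\mathbf e)$. With a bar denoting the average over a period,

$$\nu=\tfrac12\overline{\psi\textstyle\sum_l l^2\partial_lF(t\mathbf e)\mathbf e},\qquad 
\lambda:=\tfrac12\overline{\psi\,\partial_k^2\big|_{k=0}F\big(((t+kl)\mathbf e)_l\big)},\qquad 
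\sigma^2:=\overline{|\psi G_0|^2}. \tag{2}$$

The first identity is first-order perturbation theory.

Set $\kappa=\lambda/\nu$ and $\Upsilon(x)=(e^{\kappa x}-1)/\kappa$, with $\Upsilon(x)=x$ if $\kappa=0$. As usual, $h$ solves

$$\partial_th=\nu\partial_x^2h+\lambda(\partial_xh)^2+\sigma\sqrt L\,\dot{\mathcal W},\qquad x\in\mathbb T=\mathbb R/\mathbb Z, \tag{3}$$

if $Y=\Upsilon(h)$ is the Itô solution of $\partial_tY=\nu\partial_x^2Y+\sigma\sqrt L(1+\kappa Y)\dot{\mathcal W}$. Here $\dot{\mathcal W}$ is space-time white noise. The field $1+\kappa Y$ stays strictly positive [Mu, GP], so $h$ is continuous and global.

Write $\langle l\rangle=1+|l|$ and

$$\|\xi\|=\sup_{j,l}\ \langle l\rangle^{-1/2}|\xi_{j+l}-\theta_j\mathbf e|.$$

**Theorem 1.** *Assume (H1) and (H2). There are constants $\omega_2,\omega_4$, depending only on $F,F_*,G$, with the following property. Let $\varepsilon\to0$ with $\varepsilon^2N\to L\in(0,\infty)$. Put $\omega_\varepsilon=1+\omega_2\varepsilon^2+\omega_4\varepsilon^4$ and*

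$$h^N(t,j/N)=\theta_j(N^2t)-\omega_\varepsilon N^2t,$$

*interpolated linearly in space. Suppose that $\xi(0)$ is independent of the noise, that $h^N(0,\cdot)\Rightarrow h_0$ in $C(\mathbb T)$, and that $\varepsilon^{\delta-1}\|\xi(0)\|\to0$ in probability for every $\delta>0$.*

*Then for every $t_f>0$, $\sup_{t\le t_fN^2}\|\xi(t)\|\to0$ in probability, and $h^N$ converges in law in $C([0,t_f]\times\mathbb T)$ to the solution of (3) with initial value $h_0$.*

The process is stopped if it leaves the tube, an event whose probability tends to zero. Synchronous, smooth and Brownian-bridge initial phases are all allowed.

### 1.3 Two applications

Write $\Delta x_j=x_{j+1}-2x_j+x_{j-1}$ and $\nabla x_j=(x_{j+1}-x_{j-1})/2$. In both applications $\varepsilon^2N\to L$.

**Theorem 2 (oscillators).** *Let $f,g$ be smooth, and let $\dot x=f(x)$ have a stable hyperbolic limit cycle $q$ in $\mathbb R^m$, with isochron map $\Theta$. Let $D$ be a matrix, and*

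$$dX_j=[f(X_j)+D\Delta X_j]\,dt+\varepsilon g(X_j)\,dB_j,\qquad X_j(0)=q(0).$$

*Assume that the Floquet multipliers of $\dot v=(f'(q)-zD)v$ lie in the open unit disc for $0<z\le4$, and that $\nu$ below is positive. Then the lifted phases $\Theta(X_j)$, rescaled as in Theorem 1, converge to (3) with*

$$\nu=\overline{\Theta'(q)D\dot q},\qquad\lambda=\overline{\Theta'(q)D\ddot q},\qquad\sigma^2=\overline{|\Theta'(q)g(q)|^2}.$$

Both assumptions hold for every such cycle if $D$ is a positive multiple of the identity. The values of $\nu$ and $\lambda$ are those of Kuramoto's formal phase equation [Ku].

For example, take the lattice complex Ginzburg–Landau equation: $f(X)=(1+\mathrm i+\mathrm ib)X-(1+\mathrm ib)|X|^2X$, $D=d(1+\mathrm ia)$ with $d>0$, and $g=I$. In the rotating frame the linearization has negative trace and determinant $2dz(1+ab)+d^2z^2(1+a^2)$. So Theorem 2 covers the whole Benjamin–Feir stable region $1+ab>0$. Since $\Theta=\arg X-b\log|X|$, it gives

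$$\nu=d(1+ab),\qquad\lambda=d(b-a),\qquad\sigma^2=1+b^2.$$

For the second application, consider on $\mathbb Z\times\mathbb Z/N\mathbb Z$ the equation

$$du_{n,j}=\big[d\,(\Delta_n+\Delta_j)u_{n,j}+f(u_{n,j})\big]dt+\varepsilon g(u_{n,j})\,dB_{n,j}, \tag{4}$$

with $d>0$ and independent Brownian motions. Assume that $f,g$ are smooth and vanish at $0$ and $1$, that $f'(0),f'(1)<0$, and that $g\not\equiv0$ on $(0,1)$.

Assume also that the noiseless equation has a front $Q(n+ct)$ with $c>0$ and $Q'>0$, converging exponentially to $0$ at $-\infty$ and to $1$ at $+\infty$. This holds for $f(u)=u(1-u)(u-\alpha)$ with $0<\alpha<1/2$ and $d$ large enough [Zi, MP].

**Theorem 3 (fronts).** *Let $u_{n,j}(0)=Q(n)$. There are processes $\theta_j$ such that*

$$\sup_{t\le t_fN^2}\max_j\|u_{\cdot,j}(t)-Q(\cdot+c\theta_j(t))\|_{\ell^2}\to0$$

*in probability. Rescaled as in Theorem 1, they converge to (3) with $\nu=d$, $\sigma>0$ and $\lambda>0$.*

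These are weak-noise results. We make no claim at fixed $\varepsilon$, or for noise that acts on the pure phases in (4).

### 1.4 The idea

The key step of [GPS] is to apply Itô's formula to the isochron map, a coordinate in which the noiseless motion is exactly a rotation. Only a frequency shift and a martingale remain, while Floquet theory controls the distance to the cycle.

For a medium, we construct a field in which the motion is almost exactly the *linear heat flow*. It is a correction of $\Upsilon(\theta_j-\omega_\varepsilon t)$. Gradients and amplitudes have size about $\varepsilon$, and times are of order $\varepsilon^{-4}$, so the construction must be carried to fourth order. Correctors come from the perturbed test function method [PSV], and the final passage to the limit follows [BG, DT].

## 2. Linear theory

A smooth symbol $m(k)=\sum_l\check m_le^{\mathrm ikl}$ acts on sequences of polynomial growth by $(m\xi)_j=\sum_l\check m_l\xi_{j+l}$. In this way $A(t)$ and $\Phi(t,s)$ act on sequences, and $\Phi\mathbf e=\mathbf e$.

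For small $k$ there are right and left Floquet vectors $\varphi(t,k)$ and $\psi(t,k)$ for the exponent $\Lambda(k)$. They are real, smooth, periodic in $t$ and even in $k$. We normalize them by $\psi\varphi=1$, $\varphi(t,0)=\mathbf e$ and $\psi(t,0)=\psi(t)$.

Fix a smooth even cutoff $\chi(k)$ with small support, equal to $1$ near $0$. Outside its support, cut $\varphi$ off smoothly and evenly so that it vanishes for $|k|\ge1$. Extend $\Lambda$ to a smooth even function on the circle that is negative for $k\ne0$. Then

$$\Phi(\vartheta+s,\vartheta,k)=e^{s\Lambda(k)}\varphi(\vartheta+s,k)\chi(k)\psi(\vartheta,k)+\Phi^f(\vartheta+s,\vartheta,k). \tag{5}$$

The fast part $\Phi^f=(1-\chi)\Phi+\chi\Phi(1-\varphi\psi)$ and all its derivatives in $(\vartheta,k)$ are $O(e^{-cs})$. Indeed, in each of its two terms the relevant spectrum of the monodromy lies in a fixed disc of radius less than $1$. The bound follows by differentiating Cauchy's formula for powers of the monodromy.

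Put $p_j(\xi)=(\theta_{j+1}-\theta_j,a_j)$ and $\pi\xi=\xi-\theta_0\mathbf e$.

**Lemma 4.** *For $s\ge0$,*

$$|p_0(\Phi(\vartheta+s,\vartheta)\xi)|\le C\langle s\rangle^{-1}\sum_l\big(1+|l|\langle s\rangle^{-1/2}\big)^{-2}|\xi_l|.$$

*In particular, if $|\xi_l-x\mathbf e|\le\alpha+\beta|l|^{1/2}$ for some $x\in\mathbb R$ and all $l$, the left side is at most $C(\alpha\langle s\rangle^{-1/2}+\beta\langle s\rangle^{-1/4})$.*

*Proof.* The symbol of $p$ is $\operatorname{diag}(e^{\mathrm ik}-1,I)$, which maps $\varphi(t,k)$ to $O(k)$. By (5), the $n$-th derivative of the symbol of $p\Phi$ has $L^1(dk)$ norm $O(\langle s\rangle^{n/2-1})$ for $n=0,2$. Integrating by parts gives the kernel bound. The last assertion follows because $p\Phi\mathbf e=0$. ∎

Using independent two-sided noises on all of $\mathbb Z$, define the Gaussian field

$$\mathfrak g(\vartheta)=\int_{-\infty}^{\vartheta}\pi\Phi(\vartheta,s)G_0(s)\,dB(s).$$

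By (5) and Parseval's identity,

$$\mathbb E|\mathfrak g_l|^2\le C\int_0^\infty\!\!\int\Big[(|e^{\mathrm ikl}-1|^2+k^2)e^{-ck^2s}+e^{-cs}\Big]dk\,ds\le C\langle l\rangle. \tag{6}$$

Its law is periodic in $\vartheta$ and reflection invariant. Modulo multiples of $\mathbf e$, it is shift invariant in law and solves $d\mathfrak g=A\mathfrak g\,d\vartheta+G_0\,dB$. By this equation, all $\vartheta$-derivatives of its covariances grow at most polynomially in the indices, in trace norm.

## 3. Polynomials

Let $\mathcal P^0_m$ be the space of functions

$$P(\vartheta,\xi)=\sum_{i\in\mathbb Z^m}K_i(\vartheta)[\xi_{i_1},\dots,\xi_{i_m}]$$

that are invariant under $\xi\mapsto\xi+x\mathbf e$ for all $x\in\mathbb R$. Here $K$ is a symmetric kernel of bounded real multilinear forms, $T$-periodic in $\vartheta$. We require that all the seminorms $\sum_i\langle i\rangle^n\|K_i\|_{C^n}$ be finite.

Give the formal variable $\varepsilon$ degree one, and set $\mathcal P_m=\bigoplus_n\varepsilon^{2n}\mathcal P^0_{m-2n}$. "Even" and "odd" refer to the spatial reflection. We evaluate a polynomial at site $j$ by $P_j=P(\theta_j,\tau_j\xi)$. If $\varepsilon\le\rho$ and $\|\xi\|\le\rho$, then $P_j=O(\rho^m)$ for $P\in\mathcal P_m$.

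The following operators preserve $\mathcal P_m$:

$$\mathcal DP=\partial_\vartheta P+D_\xi P[A(\vartheta)\xi],\qquad
\mathcal L_0P=\mathcal DP+\frac{\varepsilon^2}2\sum_l\operatorname{tr}\partial_l^2P[G_0(\vartheta),G_0(\vartheta)].$$

So do $\Delta_0$ and $\nabla_0$, defined by applying $\Delta$ and $\nabla$ to $j\mapsto P(\vartheta,\tau_j\xi)$ at $j=0$, with $\vartheta$ fixed.

### Wick ordering

The continuous operators

$$\mathcal EP=\mathbb E\,P(\vartheta,\xi+\varepsilon\mathfrak g(\vartheta)),\qquad {:}P{:}=\mathbb E\,P(\vartheta,\xi+\mathrm i\varepsilon\mathfrak g(\vartheta))$$

are mutually inverse on $\mathcal P_m$. They commute with shifts and with the reflection. Itô's formula for $P(\vartheta+s,\Phi(\vartheta+s,\vartheta)\xi+\varepsilon\mathfrak g(\vartheta+s))$ gives $\mathcal D\mathcal E=\mathcal E\mathcal L_0$. Hence

$$\mathcal L_0\,{:}P{:}={:}\mathcal DP{:}. \tag{7}$$

### Expansions

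Put $Y_j=\Upsilon(\theta_j-\omega_\varepsilon t)$ and $Z_j=1+\kappa Y_j=e^{\kappa(\theta_j-\omega_\varepsilon t)}$. Write $\mathfrak d[\cdot]$ for the drift in Itô's formula.

**Lemma 5.** *Let $\varepsilon\le\rho$ and $\|\xi\|\le\rho$, with $\rho$ small. For $P\in\mathcal P_m$, $1\le m\le4$, each of*

$$Z_j^{-1}\mathfrak d[Z_jP_j]-(\mathcal L_0P)_j,\qquad Z_j^{-1}\Delta(ZP)_j-(\Delta_0P)_j,\qquad Z_j^{-1}\nabla(ZP)_j-(\nabla_0P)_j$$

*has the form $\sum_{n=m+1}^4P^{(n)}_j+O(\rho^5|P|)$, where $|P|$ is a fixed seminorm. The maps $P\mapsto P^{(n)}\in\mathcal P_n$ are linear and continuous. They do not depend on $N$ or $\omega_4$, and they depend on $\omega_2$ only if $n\ge m+2$. They preserve parity in the first two cases and reverse it in the third.*

*Proof.* Take $j=0$. Itô's formula expresses $Z_0^{-1}\mathfrak d[Z_0P_0]$ through $P$, its first two derivatives, and $F,F_*,G$ evaluated at $\tau_l\xi$. The term $D_\xi P[\mathbf e]$ vanishes.

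Expand the coefficients about $\theta_0\mathbf e$. The tube is convex, so the remainder of order $n$ is $O(\rho^n\langle l\rangle^{n/2})$. The decay of the kernel absorbs the power of $\langle l\rangle$. The terms of degree $m$ form $\mathcal L_0P$. Terms in which $Z_0$ is differentiated have higher degree, since $F^\theta-\omega_\varepsilon=O(\rho)$.

On the ring there are further Itô terms, because $B_l=B_{l+N}$. They involve kernel indices at distance at least $N$, and are $O(N^{-3}|P|)$.

For the other two expressions, expand $e^{\kappa(\theta_{\pm1}-\theta_0)}P(\theta_{\pm1},\tau_{\pm1}\xi)$ in $\theta_{\pm1}-\theta_0$. The parity statement follows from (H1). ∎

### The slow mode

Define the scalar sequences $\zeta=\chi\psi(\vartheta,\cdot)\,\xi$ and $w=\nabla\zeta$. Let $\mathsf c_l(\vartheta)$ be the kernel of $\chi\psi(\vartheta,\cdot)$, so that $\sum_l\mathsf c_l=\psi(\vartheta)$.

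Adding $x\mathbf e$ to $\xi$ adds $x$ to $\zeta$. Hence $\zeta_0-\theta_0$ and every $w_n$ belong to $\mathcal P_1$. Moreover $\mathcal D\zeta=\Lambda\zeta$.

For a symbol $b(k_1,\dots,k_m)$ write $b[w]=\sum_i\check b_i\,w_{i_1}\cdots w_{i_m}$. With $\Lambda_m(k)=\sum_n\Lambda(k_n)$, we have $\mathcal D(b[w])=(\Lambda_mb)[w]$.

**Lemma 6.** *Every even $R\in\mathcal P_m^0$, $m\ge1$, can be written $R=\mathcal DU+b[w]$. Here $U\in\mathcal P^0_m$ is even, and $b$ is smooth, symmetric and independent of $\vartheta$, with $b(-k)=(-1)^mb(k)$.*

*Proof.* Let $R^s(\vartheta,\xi)=R(\vartheta,\varphi\zeta)\in\mathcal P_m^0$. Each term of $R-R^s$ contains a factor $\xi-\varphi\zeta$, which evolves by $\Phi^f$ under the linear flow. The weighted kernel norms of the other factors grow at most polynomially in time. Therefore

$$U'=-\int_0^\infty(R-R^s)\big(\vartheta+s,\Phi(\vartheta+s,\vartheta)\xi\big)\,ds$$

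converges in $\mathcal P_m^0$, and $\mathcal DU'=R-R^s$.

As a polynomial in $\zeta$, $R^s$ has a smooth symbol supported in $\max_n|k_n|\le1$. By invariance, this symbol vanishes whenever some $k_n=0$. Dividing it by $\prod_n\mathrm i\sin k_n$ gives $R^s=b_\vartheta[w]$, with $b_\vartheta(k)$ smooth in $(\vartheta,k)$.

On the $n$-th Fourier mode in $\vartheta$, $\mathcal D$ acts as multiplication by $2\pi\mathrm in/T+\Lambda_m(k)$. Since $\Lambda_m$ is real, we can divide by this factor for $n\neq0$. Only the mode $n=0$ remains. Taking even parts completes the proof, since reflection sends $w_n$ to $-w_{-n}$. ∎

## 4. The corrected Cole–Hopf field

**Proposition 7.** *There are constants $\omega_2,\omega_4$, a number $\delta\in(0,1/64]$, and functions $U_j,V_j,V'_j$ of the configuration with the following property. Put $\rho=\varepsilon^{1-\delta}$. While $\|\xi\|\le\rho$,*

$$d(Y_j+Z_jU_j)=\big[\nu\Delta Y_j+\Delta(ZV)_j+\nabla(ZV')_j+Z_j\mathcal R_j\big]dt+\varepsilon Z_j\sum_l\Gamma_{j,l}\,dB_{j+l}, \tag{8}$$

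*where*

$$|U_j|+|V_j|\le C\rho,\qquad|V'_j|\le C\rho^3,\qquad|\mathcal R_j|\le C\varepsilon^{4+\delta},\qquad|\Gamma_{j,l}-\mathsf c_l(\theta_j)G_0(\theta_j)|\le\rho\gamma_l.$$

*The numbers $\gamma_l$ are deterministic and satisfy $\sum_l\gamma_l\le C$.*

*Proof.* Let (8) define the defect $\mathcal R$ of a triple $(U,V,V')$. For the zero triple,

$$\mathcal R_0=F^\theta+\varepsilon^2F_*^\theta-\omega_\varepsilon+\tfrac12\kappa\varepsilon^2|G^\theta|^2-\nu\sum_\pm\Upsilon(\theta_{\pm1}-\theta_0).$$

This is a sum of even polynomials of degrees $1$ to $4$, plus $O(\rho^5)$.

Suppose we add polynomials $U,V,V'$ of degree $m$, with $U,V$ even and $V'$ odd. By Lemma 5, the degree-$m$ term of the defect changes by $\mathcal L_0U-\Delta_0V-\nabla_0V'$. Lower degrees are unchanged, and all terms stay even. Call an expression of this form *removable*. We treat the degrees in order, writing $R$ for the current lowest term.

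**Degree 1.** Here $R=(A\xi)_0^\theta-\nu\Delta\theta_0$. Take $U=\zeta_0-\theta_0$. Write $\Lambda(k)=(2\cos k-2)m(k)$, where $m$ is smooth and even with $m(0)=\nu$. Then

$$R+\mathcal L_0U=(\Lambda\zeta)_0-\nu\Delta\theta_0=\Delta_0V,\qquad V=(m\zeta)_0-\nu\theta_0\in\mathcal P_1.$$

**Degree 2.** Write $R={:}R^{(2)}{:}+\varepsilon^2(R^{(0)}(\vartheta)-\omega_2)$ with $R^{(n)}\in\mathcal P^0_n$. Choose $\omega_2=\overline{R^{(0)}}$. The second term is then the derivative of a periodic function, so it is removable. By Lemma 6 and (7), we are left with ${:}b[w]{:}$.

We claim that there are smooth even symbols $u,v$ with

$$b=b(0)+\Lambda_2u+(2\cos(k_1+k_2)-2)v.$$

Near the origin use the coordinates $x=k_1+k_2$ and $y=k_1-k_2$. Both $b$ and $\Lambda_2$ are even in each of them. On $x=0$ we have $\Lambda_2=-\nu y^2/2+O(y^4)$, so $u(y)=\big((b-b(0))/\Lambda_2\big)\big|_{x=0}$ is smooth. Then $b-b(0)-\Lambda_2u$ is even in $x$ and vanishes at $x=0$, so it is divisible by $2\cos x-2$. Away from the origin $\Lambda_2\ne0$, and we take $v=0$. An even partition of unity proves the claim.

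After removal, the degree-2 term is $\beta\,{:}w_0^2{:}$ with $\beta=b(0)$. We show that $\beta=0$ by testing on an approximate wave train, with $\varepsilon=0$.

Let $f_2(s)=\frac12\partial_k^2|_{k=0}F(((s+kl)\mathbf e)_l)$. The corresponding first derivative vanishes by reflection symmetry. By (2) and the Fredholm alternative, the equation

$$\eta'=A(s,0)\eta+f_2-\lambda\mathbf e$$

has a periodic solution. Then

$$\xi_j(t)=s_j\mathbf e+k^2\eta(s_j),\qquad s_j=(1+\lambda k^2)t+kj,$$

solves the noiseless equation on $\mathbb Z$ up to $O(k^3)$. Since $|\xi_l-\theta_0\mathbf e|\le C|k|\langle l\rangle$, the Taylor expansions of Lemma 5 apply to it. For the correctors built so far they give

$$Z_0^{-1}\Big[\frac d{dt}(Y_0+Z_0U_0)-\nu\Delta Y_0-\Delta(ZV)_0\Big]=\beta w_0^2+O(k^3)=\beta k^2+O(k^3).$$

Even linear polynomials vanish on the sequence $(l\mathbf e)_l$. Thus $U_j$ and $V_j$ equal $k^2$ times smooth periodic functions of $s_j$, up to $O(k^3)$. The left side is therefore

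$$\dot\theta_0-1+\dot U_0-\nu\kappa k^2+O(k^3).$$

Averaging over a period in time gives $\beta=\lambda-\nu\kappa=0$.

**Degree 3.** Write $R={:}R^{(3)}{:}+\varepsilon^2R^{(1)}$ and apply Lemma 6 to both terms. The symbol of the linear term is odd and periodic, so it is divisible by $\mathrm i\sin k$. That term is thus removable with $\nabla_0$.

The cubic symbol is odd and symmetric, so

$$b=\mathrm i\beta'\sin(k_1+k_2+k_3)+b',\qquad b'=O(|k|^3).$$

The first part gives the removable term $\beta'\nabla_0\,{:}w_0^3{:}$.

The symbol $u=b'/\Lambda_3$ is smooth away from $0$ and satisfies $|\partial^\alpha u|\le C_\alpha|k|^{1-|\alpha|}$. Its dyadic piece at $|k|\sim2^{-n}$ has Fourier coefficients $O(2^{-4n}(1+2^{-n}|i|)^{-5})$. Hence $|\check u_i|\le C\langle i\rangle^{-4}$, and

$$\sum_{i\in\mathbb Z^3}\langle i\rangle^{3/4}|\check u_i|<\infty. \tag{9}$$

Let $W^i={:}w_{i_1}w_{i_2}w_{i_3}{:}$ and add $-\sum_i\check u_iW^i$ to $U$. By (7), $\sum_i\check u_i\mathcal L_0W^i={:}b'[w]{:}$, so this cancels the rest of $R$. The kernel does not decay rapidly, however, so we must estimate the errors term by term.

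Take $j=0$ and put

$$\rho_i=\varepsilon+\max_{n\in\{0,i_1,i_2,i_3\}}\Big(\sup_l\frac{|\xi_{n+l}-\theta_n\mathbf e|}{\langle l\rangle}+\frac{|\theta_n-\theta_0|}{\langle i\rangle^{1/2}}\Big).$$

Then $\rho_i\le C\rho$. For $n\in\{i_1,i_2,i_3\}$, the quantity $w_n(\theta_0,\xi)$ and its $\vartheta$-derivatives are $O(\rho_i)$.

Expand $F$ and $G$ at site $n+l$ about $\theta_{n+l}\mathbf e$. Then replace $\theta_{n+l}$ by $\theta_0$ in $A$ and $G_0$, using $|\theta_{n+l}-\theta_0|\le\rho_i(\langle l\rangle+\langle i\rangle^{1/2})$. The rapid decay of $\mathsf c_l$ absorbs the powers of $\langle l\rangle$, and we obtain

$$\mathfrak d[w_n]=(\Lambda w)_n+O(\langle i\rangle^{1/2}\rho_i^2).$$

In the same way, the covariation rate of two such factors equals the one in $\mathcal L_0$, up to $O(\langle i\rangle^{1/2}\rho_i^3)$. This bound includes the terms due to periodicity of the noise. Those are $O(\varepsilon^2/N)$ if $|i|\le N/4$. Otherwise they are $O(\varepsilon^2)$, and then $\varepsilon\langle i\rangle^{1/2}\ge c$.

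The covariances in $W^i$ are bounded uniformly in $i$, together with their $\vartheta$-derivatives. So the product rule gives

$$\big|Z_0^{-1}\mathfrak d[Z_0W^i_0]-(\mathcal L_0W^i)_0\big|\le C\langle i\rangle^{1/2}\rho_i^4. \tag{10}$$

By Lemma 5, the difference in (10) also equals $Q^i_0+O(\rho^5\langle i\rangle^C)$, where every seminorm of $Q^i\in\mathcal P_4$ grows polynomially in $i$. The computation above, applied to the Taylor coefficients, gives $|Q^i|\le C\langle i\rangle^{1/2}\rho_i^4$ for arbitrary sequences. For $\xi=\varepsilon\mathfrak g$, (6) gives $\mathbb E\rho_i^4\le C\varepsilon^4$. Thus

$$|\mathcal EQ^i(\vartheta,0)|\le C\varepsilon^4\langle i\rangle^{1/2}. \tag{11}$$

**Degree 4.** Let $\mathsf n\ge1$ be a parameter. Use the expansion with $Q^i$ for $|i|\le\mathsf n$, and use (9) and (10) for $|i|>\mathsf n$. The defect is now

$$R_j+O(\rho^4\mathsf n^{-1/4}+\rho^5\mathsf n^C),\qquad R=R^\flat-\sum_{|i|\le\mathsf n}\check u_iQ^i-\omega_4\varepsilon^4.$$

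Here $R^\flat\in\mathcal P_4$ is fixed and independent of $\omega_4$. Define $\omega_4$ by

$$\omega_4\varepsilon^4=\overline{\mathcal ER^\flat(\cdot,0)}-\sum_{i\in\mathbb Z^3}\check u_i\,\overline{\mathcal EQ^i(\cdot,0)}.$$

The series converges by (9) and (11).

Write $R={:}R'{:}+\varepsilon^4R^{(0)}(\vartheta)$, where $R'\in\mathcal P^0_4\oplus\varepsilon^2\mathcal P_2^0$. Then $\overline{R^{(0)}}=O(\mathsf n^{-1/4})$, and the mean-zero part of $\varepsilon^4R^{(0)}$ is removable.

Put $R'_{[s]}(\vartheta,\xi)=R'(\vartheta+s,\Phi(\vartheta+s,\vartheta)\xi)$, and add $\int_0^S{:}R'_{[s]}{:}\,ds$ to $U$. By (7), this replaces ${:}R'{:}$ with ${:}R'_{[S]}{:}$. Apply Lemma 4 at each site between $0$ and $l$. With (6) and Minkowski's inequality, it gives

$$\big\|\big(\pi\Phi(\vartheta+S,\vartheta)(\xi+\mathrm i\varepsilon\mathfrak g(\vartheta))\big)_l\big\|_{L^4}\le C\rho\langle l\rangle S^{-1/4}.$$

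Every term of $R'$ has at least two field factors. Hence $|{:}R'_{[S]}{:}|\le C\rho^4\mathsf n^{C_1}S^{-1/2}$ for some $C_1$.

Choose $S=\mathsf n^{2C_1+1}$. By (5), each seminorm of the degree-4 corrector is bounded by a power of $\mathsf n$. Lemma 5 then gives

$$|\mathcal R_j|\le C\big(\rho^4\mathsf n^{-1/4}+\rho^5\mathsf n^{C_2}\big).$$

Here $C_2\ge1$ is independent of $\rho$. We enlarge it so that the finitely many seminorms of this corrector used below are $O(\mathsf n^{C_2})$. Take

$$\mathsf n=\varepsilon^{-1/(2C_2)},\qquad\delta=\frac1{64C_2}.$$

The two error terms are then $\varepsilon^{4+4\delta}$ and $\varepsilon^{9/2-5\delta}$. This proves the bound on $\mathcal R$.

The correctors of degree $m\le3$ are $O(\rho^m)$, and that of degree 4 is $O(\rho^4\varepsilon^{-1/2})$. Only degree 3 contributes to $V'$. This gives the bounds on $U,V,V'$.

Finally, $Y_j$ and the linear corrector contribute $\mathsf c_l(\theta_j)G(\tau_{j+l}\xi)+O(\rho)\mathbf 1_{l=0}$ to $\Gamma_{j,l}$. The remaining correctors contribute $\rho$ times a sequence with bounded sum. For the non-local cubic corrector this follows from $\sum_i|\check u_i|<\infty$. ∎

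## 5. Proof of Theorem 1

Let $\delta,\rho$ be as in Proposition 7, and put $\rho'=\varepsilon^{1-\delta/2}$. Fix $h_*>1$; constants may depend on it. Define

$$t_1=\inf\{t:\|\xi(t)\|\ge\rho\},\qquad t_2=\inf\{t:\max_j|\theta_j-\omega_\varepsilon t|\ge h_*\},\qquad t_*=t_1\wedge t_2\wedge t_fN^2.$$

"With high probability" means with probability tending to one. By hypothesis, $\|\xi(0)\|\le\rho'$ with high probability. Estimates on $[0,t_*]$ are made on the event $t_*>0$.

### Step 1. An auxiliary process

Let $z$ be bounded and Lipschitz, with $z(y)=1+\kappa y$ on $\Upsilon([-h_*,h_*])$. With new independent Brownian motions $B'_j$, solve

$$d\hat Y=\nu\Delta\hat Y\,dt+dM,\qquad\hat Y(0)=Y(0),$$

$$dM_j=\varepsilon\mathbf 1_{t<t_*}Z_j\sum_l\Gamma_{j,l}\,dB_{j+l}+\varepsilon\mathbf 1_{t\ge t_*}\sigma z(\hat Y_j)\,dB'_j.$$

By Young's inequality, $\sum_jJ_jM_j$ has quadratic variation rate at most $C\varepsilon^2\sum_jJ_j^2$ for every vector $J$.

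Let $\mathsf P_s=e^{\nu s\Delta}$ and $I(t)=\int_0^t\mathsf P_{t-s}\,dM(s)$. The Burkholder–Davis–Gundy inequality and Parseval's identity give, for $t,t'\le t_fN^2$ and $p\ge2$,

$$\|I_j(t)-I_{j'}(t')\|_{L^p}\le C_p\,\varepsilon\big(|j-j'|^{1/2}+|t-t'|^{1/4}\big).$$

By Kolmogorov's criterion, the fields $\hat Y^N(t,j/N)=\hat Y_j(N^2t)$ are tight. The same criterion bounds the spatial Hölder norm, of exponent $1/2-\delta/8$, of the rescaled $I$. So with high probability, on $\{t_*>0\}$,

$$|\hat Y_{j+l}(t)-\hat Y_j(t)|\le C\rho'|l|^{1/2}\quad\text{for all }j,l\text{ and }t\le t_fN^2. \tag{12}$$

### Step 2. Comparison with $Y$

In operator norm on $\ell^\infty$, the discrete heat semigroup satisfies

$$\|\Delta\mathsf P_s\|\le C\langle s\rangle^{-1},\qquad\|\nabla\mathsf P_s\|\le C\langle s\rangle^{-1/2},\qquad\|(\tau_l-1)\mathsf P_s\|\le C|l|^{1/2}\langle s\rangle^{-1/4}.$$

By (8), on $[0,t_*]$ the difference $Y+ZU-\hat Y$ solves the heat equation with initial value $O(\rho)$ and source

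$$\Delta\big(Z(V-\nu U)\big)+\nabla(ZV')+Z\mathcal R.$$

Duhamel's formula gives $Y-\hat Y=O(\rho\log N)+\mathsf E$, where $\mathsf E$ comes from the last two sources. It satisfies

$$|\mathsf E_j|\le C(\rho^3N+\varepsilon^{4+\delta}N^2)\to0,$$

$$|\mathsf E_{j+l}-\mathsf E_j|\le C|l|^{1/2}(\rho^3N^{1/2}+\varepsilon^{4+\delta}N^{3/2})\le C\varepsilon|l|^{1/2}.$$

Hence

$$\sup_{t\le t_*}\max_j|Y_j-\hat Y_j|\to0. \tag{13}$$

Using (12) and $|a_j|\le\rho$, we also get, with high probability,

$$|\xi_{j+l}-\theta_j\mathbf e|\le C(\rho\log N+\rho'|l|^{1/2})\quad\text{on }[0,t_*]. \tag{14}$$

This improves the bound $\|\xi\|\le\rho$ at distances $|l|\ge(\log N)^4$.

### Step 3. Short distances

Let $S_0=(\log N)^{20}$. By high moments and a union bound, with high probability all increments of $\varepsilon\int G(\tau_l\xi)\,dB_l$ over subintervals of $[0,t_*]$ of length at most $S_0$ are at most $\rho'$. We argue pathwise on this event.

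Fix $t\le t_*$ and a site, say $0$. Put $t_0=(t-S_0)_+$ and $\vartheta=\theta_0(t_0)$. For $0\le s\le t-t_0$, define

$$x_l(s)=\xi_l(t_0+s)-(\vartheta+s)\mathbf e-\varepsilon\int_{t_0}^{t_0+s}G(\tau_l\xi)\,dB_l.$$

Since $F-\mathbf e=O(\rho)$, we have $|\theta_l(t_0+s)-\vartheta-s|\le C\rho(S_0+|l|^{1/2})$. Also

$$F(\tau_l\xi)-\mathbf e=(A(\theta_l)\xi)_l+O(\rho^2),\qquad\partial_\vartheta(A(\vartheta)\xi)_l=O(\rho).$$

It follows that

$$\dot x_l=(A(\vartheta+s)x)_l+O\big(\rho'+\rho^2(S_0+|l|^{1/2})\big).$$

Apply Duhamel's formula and Lemma 4. To bound $x(0)$, use (14) if $t_0>0$, and use $\|\xi(0)\|\le\rho'$ if $t_0=0$. In both cases

$$|p_0(\xi(t))|\le C\rho S_0^{-1/2}\log N+CS_0^2(\rho'+\rho^2)\le C\rho(\log N)^{-9}.$$

Sum this bound over sites for $|l|\le(\log N)^4$, and use (14) for larger $l$. We get $\|\xi(t)\|\le\rho/2$ on $[0,t_*]$ for small $\varepsilon$. By continuity,

$$\mathbb P(t_1\le t_*)\to0. \tag{15}$$

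### Step 4. The limit

Let $J$ be smooth on $\mathbb T$ and $J_j=J(j/N)$. Before $t_*$, the coefficient of $dB_n$ in $\sum_jJ_j\,dM_j$ is

$$\varepsilon\sum_lJ_{n-l}Z_{n-l}\Gamma_{n-l,l}=\varepsilon\big[J_nZ_n\psi(\theta_n)G_0(\theta_n)+O(\rho)\big].$$

On the event of Step 3, during each time interval of length $T$ before $t_*$, the phase $\theta_n$ moves at unit speed up to an error $O(\rho)$. During the same interval $Z_n$ changes by $O(\rho)$. So, as in [GPS], we may replace $|\psi G_0|^2(\theta_n)$ by its average $\sigma^2$ in the quadratic variation. By (13), $Z_n=z(\hat Y_n)+o(1)$.

After $t_*$ the quadratic variation has the required form by definition. Thus the bracket of $N^{-1}\sum_jJ_jM_j(N^2t)$ equals

$$L\sigma^2\int_0^t\!\!\int_{\mathbb T}J^2z(\hat Y^N)^2\,dx\,ds+o(1)$$

in probability. It is also uniformly bounded. Every limit point of $\hat Y^N$ therefore solves the martingale problem for

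$$\partial_t\hat Y=\nu\partial_x^2\hat Y+\sigma\sqrt L\,z(\hat Y)\dot{\mathcal W},\qquad\hat Y(0)=\Upsilon(h_0).$$

A solution of this martingale problem is a weak solution of the equation [KS], and it is unique because $z$ is Lipschitz [Wa]. So $\hat Y^N$ converges in law. The limit agrees with $\Upsilon(h)$ until $\max_x|h|$ reaches $h_*$.

By (13) and (15), if $t_2\le t_fN^2$ then $\hat Y^N$ leaves the open interval $\Upsilon((1-h_*,h_*-1))$, except on an event of vanishing probability. Leaving this interval is a closed event. By the portmanteau theorem, its probability has limsup at most

$$\mathbb P\Big(\max_{[0,t_f]\times\mathbb T}|h|\ge h_*-1\Big).$$

If $\hat Y^N$ stays in the interval, then with high probability $t_*=t_fN^2$, and $h^N-\Upsilon^{-1}(\hat Y^N)\to0$ uniformly. Letting $h_*\to\infty$ proves both assertions of Theorem 1. ∎

## 6. Proofs of Theorems 2 and 3

### Coordinates

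For Theorem 2, let $\mathcal X=\mathbb R^m$ and $\mathcal S=I$. For Theorem 3, let $\mathcal X=\ell^2(\mathbb Z)$, $q_n(t)=Q(n+ct)$, $T=1/c$ and $(\mathcal Su)_n=u_{n+1}$. We regard the row $X_j=u_{\cdot,j}\in q(0)+\ell^2$ as one oscillator. Because $f$ and $g$ vanish at $0$ and $1$, its drift is a smooth $\ell^2$-valued map, and $\operatorname{diag}g(X_j)$ is a smooth Hilbert–Schmidt-valued map.

In both cases the drift commutes with $\mathcal S$, and $q(t+T)=\mathcal Sq(t)$.

Let $H=\dot q(0)^\perp$. There is a smooth family of orthogonal maps $O(\theta):E\to\mathcal X$ with

$$O(\theta)\mathbf e=\dot q(\theta)/|\dot q(\theta)|,\qquad O(\theta+T)=\mathcal SO(\theta).$$

To construct it, use parallel transport and join the holonomy to the identity. This is possible because $SO(m-1)$ is connected, as is the orthogonal group of an infinite-dimensional Hilbert space [Kui].

The map $(\theta,a)\mapsto q(\theta)+O(\theta)(0,a)$ is a local diffeomorphism for small $a$. By Itô's formula it puts either system in the form (1), with $F_*$ the Itô correction. For (4) we also replace $dB_j$ by $O(\theta_j)^{-1}dB_j$. By Lévy's theorem these are again independent cylindrical Wiener processes, and the replacement makes $G$ periodic. Thus (H1) holds.

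The change of variables conjugates the monodromy operators. It also leaves (2) unchanged, because the central site there is $q(t)$ for every $k$. We may therefore check (H2) and compute the coefficients in the original variables.

### Proof of Theorem 2

The linearization is $f'(q)-(2-2\cos k)D$, so the assumptions give (H2). Differentiating $\Theta'(x)f(x)=1$ shows that $\psi=\Theta'(q)$, and (2) gives the stated coefficients. Finally, $\Theta(X_j)=\theta_j+O(|a_j|)$ modulo $T$, and $\max_j|a_j|\to0$ by Theorem 1. ∎

### Proof of Theorem 3

Let $\Psi$ be the propagator of the symmetric operator $d\Delta+\operatorname{diag}f'(q(t))$ on $\ell^2$, and put $\mathsf M=\mathcal S^{-1}\Psi(T,0)$. The monodromy at wave number $k$ is $e^{-2d(1-\cos k)T}\mathsf M$. So it suffices to check (H2) at $k=0$, and then $\nu=d$.

**The spectrum.** For $t\in[0,T]$, we have $f'(q_n(t))\le-c_0<0$ outside a fixed finite set of $n$. By Duhamel's formula, $\mathsf M$ is a compact perturbation of a strict contraction. Its spectrum in $|z|\ge1$ thus consists of isolated eigenvalues of finite multiplicity.

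All entries of $\mathsf M$ are strictly positive, and $\mathsf M$ fixes $v(0)$, where $v=\dot q>0$. Suppose $\mathsf M^*x=zx$ with $x\ne0$ and $|z|\ge1$. Then $|z||x|\le\mathsf M^*|x|$ entrywise, and pairing with $v(0)$ forces equality and $|z|=1$. By strict positivity, $x$ is a multiple of a strictly positive vector, and $z=1$.

The eigenspace is therefore one dimensional. It pairs nontrivially with $v(0)$, which excludes a Jordan block. This proves (H2) and shows that $\psi_n(t)>0$. In particular,

$$\sigma^2=\overline{\textstyle\sum_n\psi_n^2\,g(q_n)^2}>0.$$

**The nonlinearity.** By (2), $\lambda=d\,\overline{\psi\cdot\dot v}$. We find its sign by an entropy argument of the kind used for periodic-parabolic eigenvalues in [LLPZ]. Let $r_n=v_n/\psi_n$. The equations for $v$ and $\psi$ give

$$\frac d{dt}(\psi_nv_n)=d\sum_{m=n\pm1}\psi_n\psi_m(r_m-r_n). \tag{16}$$

The vectors $v(t)$ and $\psi(t)$ are fixed by $\mathcal S^{-1}\Psi(t+T,t)$ and by its adjoint, respectively. The entries $(n,n\pm1)$ of this operator are uniformly bounded below. So neighbouring entries of $v$, and of $\psi$, have bounded ratios, and $|\log r_n|\le C\langle n\rangle$ on $[0,T]$. Also $v$ decays exponentially, by the equation for $Q$.

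Hence $\mathsf H(t)=\sum_n\psi_nv_n\log r_n$ converges and may be differentiated term by term. It is $T$-periodic. Using (16) and $\dot\psi\cdot v=-\psi\cdot\dot v$, we find

$$\dot{\mathsf H}=2\psi\cdot\dot v-d\sum_n\psi_n\psi_{n+1}(r_{n+1}-r_n)(\log r_{n+1}-\log r_n).$$

Averaging over a period,

$$\lambda=\frac{d^2}2\,\overline{\sum_n\psi_n\psi_{n+1}(r_{n+1}-r_n)(\log r_{n+1}-\log r_n)}\ \ge0.$$

If $\lambda=0$, then $r_n(t)$ does not depend on $n$, and (16) shows that $\psi_nv_n$ does not depend on $t$. Since $(\psi_nv_n)(t+T)=(\psi_{n+1}v_{n+1})(t)$, it does not depend on $n$ either. This contradicts $\sum_n\psi_nv_n=1$. So $\lambda>0$.

Theorem 1 now applies. Since $\|u_{\cdot,j}-q(\theta_j)\|_{\ell^2}=|a_j|$, it gives both assertions of Theorem 3. ∎
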